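\documentclass[12pt]{amsart}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumitem,hyperref}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\im}{im}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Fil}{\mathcal{F}}
\newcommand{\Spl}{\mathcal{S}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Ed}{\mathcal{E}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\lee}{\mathfrak{s}}
\newcommand{\br}[1]{\llbracket #1\rrbracket}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Higher Steenrod operations on Khovanov homology and the slice genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

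\begin{document}
\begin{abstract}
Lipshitz-Sarkar attached to each Steenrod operation $\alpha$ a refinement $s_+^\alpha$ of Rasmussen's invariant $s$, and showed that it can differ from $s$ when $\alpha$ is $\Sq^1$ or $\Sq^2$. We prove that the sets $\{\alpha: s_+^\alpha(K)\neq s(K)\}$ arising from knots $K$ are exactly the finite sets closed under left divisors. In particular, for every $k$ there is a topologically slice knot whose sliceness is obstructed by $\Sq^{2^k}$, and by the Lipshitz-Sarkar invariants of no other operation. The proof realizes every map from a finite spectrum to the sphere as the leading term of the Lee class of a knot. It follows that each nonzero element of a positive stable stem determines the slice genus of some knot.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Khovanov stable homotopy and the slice genus}
In \cite{Ras10}, Rasmussen extracted from Khovanov homology \cite{Kho00} a concordance invariant $s$. There is a version $s^\F$ for every field $\F$, and it bounds the smooth slice genus: $|s^\F(K)|\le 2g_4(K)$.

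In \cite{LS14a}, Lipshitz-Sarkar constructed finite spectra $\X^q(L)$ with $\widetilde H^h(\X^q(L))=Kh^{h,q}(L)$, so the mod $p$ Steenrod algebra $\A_p$ acts on $Kh(L;\F_p)$. For each $\alpha\in\A_p$ of positive degree, they then defined four concordance invariants $r_\pm^\alpha$, $s_\pm^\alpha$ \cite{LS14b}. Each differs from $s^{\F_p}$ by at most $2$, and each is at most $2g_4$ in absolute value. They found knots on which $s_+^{\Sq^1}$ and $s_+^{\Sq^2}$ differ from $s^{\F_2}$.

These first two squares have since had several applications. Lawson-Lipshitz-Sarkar \cite{LLS20} used $\Sq^2$ to compute the slice genus of infinite families of knots, and Dunfield-Lipshitz-Sch\"utz \cite{DLS23} studied the refinements of Bockstein type through local equivalence. Grlj \cite{Grl26} recently combined $\Sq^2$ with an operator of Sano to reprove that the Conway knot is not slice.

\subsection{Higher Steenrod operations}
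Much less is known about the higher operations. Every $\Sq^n$ is nonzero on the Khovanov homology of some knot \cite{LLS20}, but in those examples it is produced from lower squares by the Cartan formula. Cantero Mor\'an \cite{CM20} gave combinatorial candidates for all of the squares, and Rajapakse \cite{Raj26} proved that the second of them is $\Sq^2$. This leaves open whether the higher operations obstruct sliceness in new cases, a question raised in \cite{Grl26}.

We show that they do, and we find all of the implications among the invariants $s_+^\alpha$. Let $\A^+$ be the set of nonzero homogeneous elements of positive degree in the algebras $\A_p$, for all primes $p$. We call $\beta\in\A^+$ a \textit{left divisor} of $\alpha$ if $\alpha=\beta\gamma$ for some homogeneous $\gamma$, possibly of degree $0$. For a knot $K$, put
\[
S(K)=\{\alpha\in\A^+ : s_+^\alpha(K)\neq s^{\F_p}(K), \text{ where } \alpha\in\A_p\}.
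\]

\begin{theorem}\label{main}
A subset $S\subset\A^+$ equals $S(K)$ for some knot $K$ if and only if $S$ is finite and contains every left divisor of each of its elements. For each such $S$, there is a knot $J$ with Alexander polynomial $1$ such that $s^\F(J)=0$ for every field $\F$, and
\[
s_+^\alpha(J)=2\quad\text{for }\alpha\in S,\qquad r_\pm^\alpha(J)=s_\pm^\alpha(J)=0\quad\text{for }\alpha\in\A^+\setminus S.
\]
\end{theorem}

Knots with Alexander polynomial $1$ are topologically slice \cite{FQ90}. Since $\Sq^{2^k}$ is indecomposable, we may take $S=\{\Sq^{2^k}\}$.

\begin{corollary}\label{squares}
For every $k\geq0$, there is a topologically slice knot $J_k$ with $s_+^{\Sq^{2^k}}(J_k)=2$, on which all Rasmussen invariants vanish, as do the four invariants of every other operation at every prime. The knots $J_k$ are linearly independent in the smooth concordance group.
\end{corollary}

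These results come from a realization theorem. If $Kh(K;\Z)$ vanishes in quantum gradings below $j$, then the Lee class of $K$ has a well-defined leading term $\psi\in Kh^{0,j}(K;\Z)$ (Definition \ref{bounded}). The pair $(\X^j(K),\psi)$ turns out to be essentially arbitrary.

\begin{theorem}\label{realization}
Let $z:X\to S^0$ be a map of finite spectra. There are a knot $K$ with Alexander polynomial $1$ and an odd integer $j>0$ such that:
\begin{enumerate}
\item $Kh^{*,q}(K;\Z)=0$ for $q<j$;
\item there is an equivalence $\X^j(K)\simeq X$ under which $\psi=\pm z^*(1)$, for either orientation of $K$;
\item $g_4(K)\leq (j+3)/2$, with equality if $z$ has no section.
\end{enumerate}
\end{theorem}

The last statement shows that the Khovanov spectrum contains slice obstructions which none of the invariants $r_\pm^\alpha$, $s_\pm^\alpha$ can see.

\begin{corollary}\label{stems}
Let $\theta\in\pi_k^s$ be nonzero, with $k>0$. There is a topologically slice knot $K$, whose Rasmussen invariant $s$ is the same over all fields, such that $\X^{s-1}(K)$ is a shift of the mapping cone of $\theta$ and $g_4(K)=s/2+1$. If all operations in $\A^+$ vanish on this cone, as they do for $\theta=\eta^2$, then $\theta$ obstructs the sliceness of a topologically slice knot on which every $s^\F$, $r_\pm^\alpha$ and $s_\pm^\alpha$ is zero.
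\end{corollary}

We do not determine $r_+^\alpha(J)$ for $\alpha\in S$. We also make no claim about other slice obstructions on these knots, such as the one in \cite{Grl26}.

\subsection{Outline of the proof}
In the lowest quantum grading of a diagram, Khovanov homology and the Khovanov spectrum are given by the independence complex of a bipartite circle graph \cite{GMS18,CMS20}. We instead build a link from an arbitrary graph, with a closed $2$-braid at each vertex and a highly twisted $4$-strand cable along each edge. In low quantum gradings, such a cable behaves as though it passes through a $1$-handle, so its crossings with the other cables do not matter. This principle is due to Rozansky \cite{Roz10} and Willis \cite{Wil21}, and it was applied to Rasmussen's invariant in \cite{MMSW23}. We prove the estimate that we need from scratch. To pass from links to knots, we attach bands tied in positive trefoils, in the spirit of Rudolph \cite{Rud93}. For a recent realization result on the level of homology groups, see \cite{Tor26}.

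Section \ref{background} fixes notation. Section \ref{graphs} constructs the link of a graph and computes the low-degree homology of its partial resolutions. Section \ref{realizing} locates the Lee class and proves Theorem \ref{realization}, and Section \ref{computing} deduces the other results. The estimate for cables is proved in Appendix \ref{cables}, and two lemmas on simplicial complexes are proved in Appendix \ref{simplicial}.

\section{Background and definitions}\label{background}

\subsection{The Khovanov spectrum}
Coefficients are in $\Z$ unless indicated. We use the following three facts.
\begin{enumerate}[label=(X-\arabic*),ref=(X-\arabic*)]
\item\label{cube} Up to a shift, $\X^q(D)$ is the total cofiber of a cube of finite spectra lifting Khovanov's cube, with arrows from $1$-smoothings to $0$-smoothings \cite{LLS20}. Given a set $V$ of crossings, we may first take total cofibers in the other directions. This leaves a $V$-cube whose vertices have the Khovanov homology of the partial resolutions as cohomology, and whose edges induce the saddle maps.
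\item\label{maps} The map $F_\Sigma:Kh^{h,q}(L)\to Kh^{h,q+\chi(\Sigma)}(L')$ of an oriented cobordism is induced, up to sign, by a map of spectra \cite[Section 3]{LS14b}.
\item\label{kunneth} The K\"unneth isomorphism for a split union is induced by an equivalence $\X(L\sqcup L')\simeq\X(L)\wedge\X(L')$ \cite[Theorem 1]{LLS20}. In particular, the Cartan formula holds.
\end{enumerate}

\subsection{Lee classes and the refined invariants}
Let $C(L)$ be the Bar-Natan complex, built from $\Z[x]/(x^2-x)$. The generators of quantum grading at least $q$ span a subcomplex $\Fil_q$, and we have maps
\[
Kh^{0,q}(L)\xleftarrow{\ \pi\ }H^0(\Fil_q)\xrightarrow{\ \iota\ }H^0(C(L)).
\]
An orientation $o$ determines a cycle $\lee_o$, which labels each circle of the oriented resolution by $x$ or $1-x$. We write $\bar o$ for the reverse of $o$. The classes $\lee_o$ form a basis of $H^*(C(L))$. An oriented cobordism $\Sigma:(L,o)\to(L',o')$ induces a filtered map of degree $\chi(\Sigma)$ lifting $F_\Sigma$. If every component of $\Sigma$ meets $L$, this map sends the class of $\lee_o$ to that of $\pm\lee_{o'}$ (see \cite{Ras10}, \cite[Section 2]{LS14b} and \cite{San18}). All of our cobordisms will have this property.

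\begin{definition}[\cite{LS14b}]
Let $K$ be a knot, let $\alpha\in\A^+$ lie in $\A_p$, and use $\F_p$ coefficients. An odd integer $q$ is \textit{$\alpha$-full} if $\iota(\pi^{-1}(\im\alpha))$ is all of $H^0(C(K))\cong\F_p^2$, and is \textit{$\alpha$-half-full} if this subspace is nonzero. Put
\[
s_+^\alpha(K)=\max\{q\text{ $\alpha$-full}\}+3,\qquad r_+^\alpha(K)=\max\{q\text{ $\alpha$-half-full}\}+1.
\]
Finally, $s_-^\alpha(K)=-s_+^\alpha(\overline K)$ and $r_-^\alpha(K)=-r_+^\alpha(\overline K)$, where $\overline K$ is the mirror.
\end{definition}

These are concordance invariants \cite[Theorem 1]{LS14b}. Write $s=s^{\F_p}(K)$. The map $\iota$ is onto exactly when $q\le s-1$, and is nonzero exactly when $q\leq s+1$. Hence $r_+^\alpha,s_+^\alpha\in\{s,s+2\}$. We have $s_+^\alpha=s+2$ exactly when $s-1$ is $\alpha$-full, and $r_+^\alpha=s+2$ exactly when $s+1$ is $\alpha$-half-full.

\begin{definition}\label{bounded}
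A link $L$ is \textit{$j$-bounded} if $Kh^{*,q}(L)=0$ for $q<j$. In this case $\Fil_j\to C(L)$ is a quasi-isomorphism, and we define
\[
\psi(L,o)=\pi\iota^{-1}(\lee_o)\in Kh^{0,j}(L).
\]
\end{definition}

This class is an analogue of Plamenevskaya's transverse invariant \cite{Pla06}. If $L$ is $j$-bounded and $L'$ is $(j+\chi(\Sigma))$-bounded, then
\begin{equation}\label{natural}
F_\Sigma\,\psi(L,o)=\pm\psi(L',o').
\end{equation}

The next notion will control $r_-^\alpha$ and $s_-^\alpha$.

\begin{definition}
An \textit{inert class of level $s$} on $(L,o)$ is a class $\omega\in H^0(\Fil_{s+1})$ such that $\iota(\omega)=\pm\lee_o\pm\lee_{\bar o}$, and every $\alpha\in\A^+$ annihilates the mod $p$ reduction of $\pi(\omega)$.
\end{definition}

The generator $1=x+(1-x)$ is an inert class of level $0$ on the unknot $U$. By \ref{maps}, a cobordism $\Sigma$ carries inert classes of level $s$ to inert classes of level $s+\chi(\Sigma)$.

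\begin{lemma}\label{inert}
Suppose that $L$ is $j$-bounded, that $\psi(L,o)=\pm\psi(L,\bar o)$, and that $Kh^{h,j+2}(L)=0$ for $h\geq2$. Then $L$ has an inert class of level $j+1$.
\end{lemma}
\begin{proof}
One of the classes $\iota^{-1}(\lee_o\pm\lee_{\bar o})\in H^0(\Fil_j)$ is killed by $\pi$, so it lifts to some $\omega\in H^0(\Fil_{j+2})$. The Bockstein kills $\pi(\omega)$ because this class is integral. Operations of higher degree land in zero groups.
\end{proof}

\subsection{The bracket of a cable}\label{bracket}
We use Bar-Natan's bracket $\br{\,\cdot\,}$ in the dotted cobordism category with $x^2=0$, along with delooping and Gaussian elimination \cite{BN05,BN07}. The shift $\{m\}$ raises the quantum grading by $m$. We place the $0$- and $1$-smoothings of a crossing in bidegrees $(-\frac12,-\frac12)$ and $(\frac12,\frac12)$. Then the bracket is invariant under Reidemeister II and III moves, and a negative curl shifts it by $(\frac12,\frac32)$. For an oriented diagram of writhe $w$,
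\begin{equation}\label{writhe}
Kh^{h,q}(D)=H^{h-w/2,\,q-3w/2}\br D.
\end{equation}

Consider tangles with $n$ ends on the left and $n$ on the right, where $n=2$ or $4$. We multiply them by juxtaposition, and we identify each with its bracket. A \textit{cap} is a tangle with all of its ends on one side. For $n=2$, let $a$ be the crossingless cap with ends on the left. For $n=4$, there are two such caps, $a=(12)(34)$ and $b=(14)(23)$. Their reflections are $\bar a$ and $\bar b$. The tangles $y\bar y'$ with $y,y'\in\{a,b\}$ are called \textit{split}. Define
\[
E=a\bar a\{1\}\quad(n=2),\qquad E=\bigl[a\bar a\{2\}\oplus b\bar b\{2\}\longrightarrow a\bar b\{3\}\bigr]\quad(n=4).
\]
Both complexes start in homological degree $0$, and the differential is the difference of the two saddles. Let $\epsilon:\Id\to E$ have as components the cobordisms made of $n/2$ saddles. This is a chain map, since both composites $\Id\to a\bar b$ are a disk. Let $R$ be its fiber, so that we have an exact triangle $R\to\Id\to E$.

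\begin{definition}
For $n=4$, we say that the halves $a$ and $\bar b$ are \textit{on}, and that $b$ and $\bar a$ are \textit{off}. For $n=2$, no half is on. The \textit{weight} of $y\bar y'\{m\}$ is $m-1$ minus the number of its halves that are on. Let $\Spl_w$ be the set of shifted split tangles of weight at least $w$. Let $\Hi_M$ be the set of crossingless tangles without closed components, shifted by at least $M$.
\end{definition}

Every term of $E$ has weight $0$. We write $\langle\,\cdots\rangle$ for closure under cones, homological shifts and homotopy equivalence.

Let $B_4(N)$ be the blackboard $4$-cable of a strand with $N$ negative curls. Let $B_2(N)$ be the blackboard $2$-cable of a strand with $N$ right-handed trefoils, each followed by three negative curls. We will often use that a cap, with or without crossings, can be retracted along a blackboard cable by Reidemeister II and III moves.

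\begin{proposition}\label{cable}
Fix $M$. For all large $N$, the tangle $B=B_n(N)$ satisfies $R^kB\in\langle\Spl_{2k},\Hi_M\rangle$ for every $k\geq0$. For $n=2$, the complex $REB$ is equivalent to $a\bar a\{3\}$ in homological degree $1$.
\end{proposition}

The proof is in Appendix \ref{cables}.

\section{The link of a graph}\label{graphs}

Let $G$ be a finite graph with vertex set $V$ and edge set $\Ed$. We allow multiple edges, but not loops. Its \textit{independence complex} $I(G)$ has as faces the subsets of $V$ that contain no edge.

For each $i\in V$, draw in a separate disk a closed $2$-braid with one crossing $c_i$, whose $1$-smoothing is the trivial braid. For each edge at $i$, remove from this picture a small disk meeting both strands, called a \textit{hole}. A hole has two crossingless fillings. We call the two parallel strands \textit{off}, and the turnback \textit{on}. The four ends divide the boundary of a hole into two \textit{middle arcs}, which lie between the strands of the braid, and two \textit{side arcs}.

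For each edge, choose a generic path from a side arc of one of its holes to a middle arc of the other. The paths avoid the holes and the $c_i$, pass over the braids, and cross each other arbitrarily. Join the four ends of the first hole to those of the second by the blackboard $4$-cable of the path, with no crossings inside the holes. Finally, insert $B=B_4(N)$ into each cable, with its left side facing the first hole. Call the resulting diagram $D$.

The two uses of the word ``on'' agree. Indeed, replace a copy of $B$ by a split tangle and retract its halves. Then $a$ fills the first hole with the turnback, and $\bar b$ fills the second hole with the turnback.

For $v\subset V$, let $D_v$ be obtained from $D$ by giving $c_i$ the $1$-smoothing if $i\in v$, and the $0$-smoothing otherwise. Put
\[
j_v=|\Ed|-|V|-|v|.
\]
Suppose that all holes at $i$ are filled, and that $k_i$ of them are on. We call $i$ \textit{violated} if $i\in v$ and $k_i>0$. A closed $2$-braid picture with $t\geq1$ turnbacks has $t$ circles. So the number of circles at $i$ is
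\begin{equation}\label{circles}
\begin{cases}
1+k_i&\text{if } i\notin v,\\
2+k_i&\text{if $i\in v$ is not violated},\\
k_i&\text{if $i$ is violated}.
\end{cases}
\end{equation}

The two components of $\epsilon$ give cobordism maps $B\to a\bar aB\{2\}$ and $B\to b\bar bB\{2\}$. Each turns on exactly one hole of the edge $e$. If that hole is at $i$, we call the map $\kappa_e$ the \textit{cut of $e$ towards $i$}. The fiber $\Phi_e$ of $\kappa_e$ is an extension of two complexes. One is $RB$. The other, which we call $\Gamma$, consists of the remaining two terms of $EB$. After retracting, $\Gamma$ fills the hole at $i$ with $[\text{off}\to\text{on}\{1\}]$, turns the other hole on, and shifts by $\{2\}$. We assign $\Gamma$ the weight $2$.

\begin{lemma}\label{estimate}
There is an $M\geq0$, independent of $N$, with the following property. In $D_v$, replace each copy of $B$ by an element of $\Spl_0$, an element of $\Hi_M$, or the complex $\Gamma$ of a cut towards a vertex outside $v$. If an element of $\Hi_M$ is used, then the homology vanishes in degrees $q\leq j_v+2$. Otherwise, it vanishes in degrees $q<j_v+\xi$, where the \emph{excess} $\xi$ is the sum of the weights plus twice the number of violated vertices.
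\end{lemma}
\begin{proof}
Apart from shifts, there are finitely many possible replacements, and they do not depend on $N$. All of the shifts are nonnegative. So the first claim holds for large $M$.

For the second claim, retract all of the cables. The complex $[\text{off}\to\text{on}\{1\}]$ is a crossing shifted by $\{\frac12\}$. It lies at a vertex $i\notin v$, where $c_i$ has become a turnback. All such crossings can therefore be removed as negative curls, and each is replaced by $\text{off}\{2\}$ up to a homological shift. Thus $\Gamma$ has the same effect as a split tangle with one half on and shift $4$, which has weight $2$. We are left with a crossingless diagram. Its total shift is the sum of the weights plus $|\Ed|+\sum_i k_i$. Subtracting the number of circles given by (\ref{circles}), we see that its lowest degree is $j_v+\xi$.
\end{proof}

We now fix this $M$, and then fix $N$ as in Proposition \ref{cable}. An edge is \textit{internal} to $v$ if both of its ends lie in $v$.

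\begin{proposition}\label{vertices}
For every $v$, we have $H^{*,q}\br{D_v}=0$ for $q<j_v$. Moreover:
\begin{enumerate}
\item If $v$ has an internal edge, then $H^{*,j_v}\br{D_v}=0$. If it has two disjoint internal edges, then also $H^{*,j_v+2}\br{D_v}=0$.
\item If $v$ is independent, then $H^{*,j_v}\br{D_v}$ is $\Z$, in homological degree $0$. Cutting each edge towards a vertex outside $v$ maps this group isomorphically to the lowest-degree homology of an unlink. The saddles at the $c_i$ induce an isomorphism $H^{0,j_\emptyset}\br{D_\emptyset}\to H^{0,j_v}\br{D_v}$.
\item If $v$ is independent, then $H^{h,j_v+2}\br{D_v}=0$ for $h\geq2$.
\item Suppose that $v$ has exactly one internal edge, or that its internal edges all meet one vertex $w$ and have at least two distinct other ends. Then $H^{h,j_v+2}\br{D_v}=0$ for $h\neq0$.
\end{enumerate}
\end{proposition}
\begin{proof}
For each edge $e$ that is not internal, choose a cut $\kappa_e$ towards a vertex outside $v$. For a set $P$ of such edges, let $T_P$ be obtained by putting $\Phi_e$ at each $e\in P$, cutting the other non-internal edges, and leaving the internal edges alone. Then $\br{D_v}$ is an iterated extension of the complexes $T_P$. The cuts give a map $\kappa:\br{D_v}\to T_\emptyset$, whose fiber is an iterated extension of the $T_P$ with $P\ne\emptyset$.

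We decompose $T_P$ further, using Proposition \ref{cable} and, at each internal edge, the triangle $RB\to B\to EB$. By Lemma \ref{estimate}, we may ignore the pieces involving $\Hi_M$. In every other piece:
\begin{itemize}
\item all weights are nonnegative, and each edge of $P$ has weight at least $2$;
\item each internal edge either has weight at least $2$, or carries a term of $E$ and so has a violated end.
\end{itemize}
The vanishing below $j_v$ and claim (1) follow.

Let $v$ be independent. Then $\kappa$ is an isomorphism in degree $j_v$. By (\ref{circles}), $T_\emptyset$ is equivalent to $|\Ed|+|V|+|v|$ circles shifted by $2|\Ed|$. Its homology in degree $j_v$ is spanned by $x\otimes\cdots\otimes x$. The same cuts may be used for $D_\emptyset$, and they commute with the saddles at the $c_i$. After cutting, each of these saddles splits a circle, so it sends $x\otimes\cdots\otimes x$ to $x\otimes\cdots\otimes x$. This proves (2).

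Next, suppose that all edges but one are cut. The remaining cable has a crossingless cap at each end, so it can be retracted too. The diagram is therefore an unlink of writhe $0$, and its homology lies in homological degree $0$. For independent $v$, it follows that $T_P$ has homology only in homological degrees $0$ and $1$ when $|P|\leq1$. When $|P|\geq2$, the excess is at least $4$. This proves (3).

In (4), only $T_\emptyset$ contributes in degree $j_v+2$. If there is one internal edge, the previous paragraph applies. Otherwise, a piece of excess $2$ must carry a term of $E$ on every internal edge, and $w$ must be its only violated vertex. No internal edge then carries $a\bar b$, so this piece lies in homological degree $0$.
\end{proof}

\section{Realizing the Lee class}\label{realizing}

Fix a map $z:X\to S^0$ of finite spectra. By Lemma \ref{graph}, there are a graph $G$ and a maximal independent set $\sigma=\{0,1,\ldots,m\}$ with the following properties.
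\begin{enumerate}[label=(G-\arabic*),ref=(G-\arabic*)]
\item\label{Gtype} The map $\Sigma^{-m}I(G)\to S^0$ that collapses the complement of the open facet $\sigma$ is equivalent to $\pm z$.
\item\label{Godd} Each vertex outside $\sigma$ is joined to $\sigma$ by an odd number of edges.
\item\label{Gridge} For each $i\in\sigma$, exactly one vertex $i'$ has $i$ as its only neighbor in $\sigma$, and it is joined to $i$ by a single edge.
\item\label{Gmatch} The only edges among $0,1,\ldots,m,1',\ldots,m'$ are the edges $ii'$ for $1\leq i\leq m$.
\end{enumerate}

\begin{lemma}\label{orient}
The holes and paths can be chosen so that $D$ has an orientation $o$ with these properties. The crossing $c_i$ is negative for $i\in\sigma$ and positive otherwise. Each cable has two strands running each way. Every cut towards a vertex outside $\sigma$ is an oriented cobordism.
\end{lemma}
\begin{proof}
For $i\in\sigma$, orient the two strands of the braid in parallel. For $i\notin\sigma$, orient them oppositely. In the second case the two directions are exchanged at $c_i$, and we also exchange them at every hole whose edge leads to $\sigma$. The number of exchanges is even by \ref{Godd}, so this is consistent. The signs of the $c_i$ are as claimed.

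It remains to match the orientations along the cables. Record whether each of the four ends of a hole enters or leaves it, reading around the hole from the arc that meets the path. If an edge meets $\sigma$, use a side arc at its end in $\sigma$ and a middle arc at its other end. Both holes then read $\pm(+,+,-,-)$. Passing to the opposite middle arc changes the sign, so the orientations can be matched. The cut towards the end outside $\sigma$ is $b\bar b$, which is oriented.

If an edge misses $\sigma$, both of its holes read $\pm(+,-,+,-)$. Place such holes next to the crossings $c_i$. Moving a hole to the other side of $c_i$ changes its sign, so again the orientations can be matched. Both cuts of such an edge are oriented.
\end{proof}

Let $D^+$ be obtained from $D$ by giving the crossings $c_i$, $i\in\sigma$, their oriented smoothings. Put
\[
j_0=|\Ed|-3|\sigma|,\qquad j^+=j_0+|\sigma|.
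\]

\begin{proposition}\label{link}
The link $D$ is $j_0$-bounded, and there is an equivalence $\X^{j_0}(D)\simeq X$ under which $\psi(D,o)$ and $\psi(D,\bar o)$ are $\pm z^*(1)$. The link $D^+$ is $j^+$-bounded, and $Kh^{*,j^+}(D^+)\cong\Z$ is generated by each of $\psi(D^+,o)$ and $\psi(D^+,\bar o)$. Finally, $Kh^{h,j^++2}(D^+)=0$ for $h\geq2$.
\end{proposition}
\begin{proof}
The crossings that involve cables cancel in the writhe, so $D$ has writhe $|V|-2|\sigma|$. By (\ref{writhe}), the complex $\br{D_v}$ enters the Khovanov complex of $D$ with bidegree shift
\[
\bigl(|v|-|\sigma|,\ |v|+|V|-3|\sigma|\bigr).
\]
This carries $j_v$ to $j_0$, so $D$ is $j_0$-bounded by Proposition \ref{vertices}. Let $\Y$ be the $V$-cube given by \ref{cube} in quantum grading $j_0$, shifted so that its total cofiber is $\X^{j_0}(D)$. Its vertices are finite spectra, so parts (1) and (2) of Proposition \ref{vertices} determine them. We have $\Y(\emptyset)\simeq S^{-|\sigma|}$. The map $\Y(v)\to\Y(\emptyset)$ is an equivalence for $v\in I(G)$, and $\Y(v)$ is contractible for all other $v$. Lemma \ref{total} and \ref{Gtype} now give
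\[
\X^{j_0}(D)\simeq\Sigma^{-|\sigma|}\Sigma I(G)\simeq X,
\]
and they identify $\pm z$ with the projection onto the face $\{v\supset\sigma\}$ of the cube.

This face is the cube of $D^+$, with quantum gradings lowered by $|\sigma|$. So $D^+$ is $j^+$-bounded. Since $\sigma$ is maximal, the projection from the complex of $D^+$ to that of $D_\sigma$ is an isomorphism on homology in degree $j^+$. In the Bar-Natan complexes, the filtered maps
\[
C(D)\longleftarrow C(D^+)\longrightarrow C(D_\sigma)
\]
both preserve the cycle $\lee_o$. By Proposition \ref{vertices}(2), Lemma \ref{orient} and (\ref{natural}), the cuts send $\psi(D_\sigma,o)$ to the class $\psi$ of an unlink, which is $\pm x\otimes\cdots\otimes x$. Hence $\psi(D_\sigma,o)$ and $\psi(D^+,o)$ are generators, and $\psi(D,o)=\pm z^*(1)$. The same argument applies to $\bar o$.

For the last claim, we examine $H^{*,j_v+2}\br{D_v}$ for $v\supset\sigma$, which enters with homological shift $|v|-|\sigma|$. For $v=\sigma$, apply Proposition \ref{vertices}(3). For $v=\sigma\cup\{w\}$, property \ref{Gridge} lets us apply Proposition \ref{vertices}(4), and the contribution lies in homological degree $1$. If $v\setminus\sigma$ contains two vertices, then by \ref{Gridge} they can be joined to two distinct vertices of $\sigma$. There is no contribution in this case, by Proposition \ref{vertices}(1).
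\end{proof}

\begin{lemma}\label{surface}
The link $D$ bounds an oriented surface in $B^4$ of Euler characteristic $-j_0-2$, made of saddles followed by disks.
\end{lemma}
\begin{proof}
Give each $c_i$ its oriented smoothing, except at $1,\ldots,m,1',\ldots,m'$. This uses $|V|-2m$ saddles. Call a vertex \textit{spare} if it is not listed in \ref{Gmatch}. Each edge other than $11',\ldots,mm'$ has a spare end, and we cut the edge towards that end. This uses $2(|\Ed|-m)$ saddles. By (\ref{circles}), we now have two circles at the vertex $0$, and $(|V|-2m-1)+(|\Ed|-m)$ circles at the spare vertices.

The cable of $ii'$ has a one-crossing cap at each end. Retracting it leaves a split piece with the shadow of the Hopf link. The $00$-smoothing of this piece is $\bar ab$, which is one circle, so the piece is a two-component unlink. In all, we have an unlink with $|V|+|\Ed|-m+1$ components. Capping it off gives
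\[
\chi=(|V|+|\Ed|-m+1)-(|V|-2m)-2(|\Ed|-m)=3m+1-|\Ed|=-j_0-2.\qedhere
\]
\end{proof}

Next we pass from links to knots. Let $L$ be an oriented link with $\ell$ disjoint bands attached compatibly with its orientation. Perform surgery along the bands, and insert $B_2(N')$ in the two parallel strands of each band. Call the result $L^\sharp$. Cutting the bands gives a cobordism $L^\sharp\to L$ made of $\ell$ saddles.

\begin{lemma}\label{bands}
Suppose that $L$ is $j$-bounded and $N'$ is large. Then $L^\sharp$ is $(j+\ell)$-bounded, and the cobordism induces an isomorphism $Kh^{*,j+\ell}(L^\sharp)\to Kh^{*,j}(L)$. If $Kh^{h,j+2}(L)=Kh^{h-1,j}(L)=0$, then $Kh^{h,j+\ell+2}(L^\sharp)=0$.
\end{lemma}
\begin{proof}
The tangle $B=B_2(N')$ contributes nothing to the writhe. It is an iterated extension of $EB\simeq a\bar a\{1\}$, of $REB$, and of $R^2B\in\langle\Spl_4,\Hi_{M'}\rangle$. Here $M'$ may be as large as we please, by Proposition \ref{cable}. As in Lemma \ref{estimate}, the pieces involving $\Hi_{M'}$ then have no homology in degrees $q\leq j+\ell+2$. Every other piece is the Khovanov complex of $L$, with quantum shift $\ell$ plus the sum of the weights. The only piece of total weight $0$ has $EB$ in every band, and the map to it is the cobordism map. The only other pieces of total weight less than $4$ have one copy of $REB$. They have weight $2$ and homological shift $1$.
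\end{proof}

\begin{proof}[Proof of Theorem \ref{realization}]
Choose a connected Seifert surface for $D$, and $\ell$ disjoint arcs that cut it into a disk. By stabilizing the surface, we may assume that $j=j_0+\ell$ is positive. Neighborhoods of the arcs are bands, and surgery along them turns $D$ into the unknot. Let $K=D^\sharp$. This knot is obtained from the unknot by a sequence of satellite operations of winding number $0$, so its Alexander polynomial is $1$.

Claims (1) and (2) follow from Proposition \ref{link}, Lemma \ref{bands}, \ref{maps} and (\ref{natural}). By Lemma \ref{surface}, $K$ bounds a connected surface of Euler characteristic $-j-2$. So $j$ is odd and $g_4(K)\leq(j+3)/2$.

Since $K$ is $j$-bounded, we have $s^\F(K)\geq j+1$, and so $g_4(K)\geq(j+1)/2$. Suppose that equality holds. Then there is a connected cobordism $K\to U$ of Euler characteristic $-j-1$. By (\ref{natural}), it sends $\psi$ to the generator $\pm x$ of $Kh^{0,-1}(U)$. By \ref{maps}, we obtain a map $S^0=\X^{-1}(U)\to\X^j(K)\simeq X$ whose composite with $z$ has degree $\pm1$. Hence $z$ has a section.
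\end{proof}

\begin{lemma}\label{companion}
The knot $K$ can be chosen to have an inert class of level $j+1$. There is also a knot $W$ with Alexander polynomial $1$ and $s^\F(W)=2g_4(W)=j+1$ for all $\F$, such that $W$ and $\overline W$ have inert classes of levels $j+1$ and $-j-1$.
\end{lemma}
\begin{proof}
Move the bands off the crossings $c_i$, so that they are attached to $D^+$ as well. Take $N'$ large enough for both links. By Proposition \ref{link} and Lemmas \ref{bands} and \ref{inert}, the link $(D^+)^\sharp$ has an inert class of level $j^++\ell+1$. Restoring the crossings $c_i$, $i\in\sigma$, gives a cobordism $(D^+)^\sharp\to K$ with $|\sigma|$ saddles. It carries this class to one of level $j+1$.

Let $W=U^\sharp$, using the $j+1$ bands that come from a Seifert surface of genus $(j+1)/2$ for the unknot. Its Alexander polynomial is $1$ as before. By Lemma \ref{bands}, it is $j$-bounded and has a cobordism of genus $(j+1)/2$ to $U$. This determines $s^\F(W)$ and $g_4(W)$. Lemmas \ref{bands} and \ref{inert} give the inert class on $W$. The inert class on $\overline W$ is the image of $1$ under a cobordism $U\to\overline W$ of genus $(j+1)/2$.
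\end{proof}

\section{Computing the refined invariants}\label{computing}

In this section, $t$ denotes either $r_+^\alpha$ or $s_+^\alpha$, and $-K$ is the reverse of $\overline K$. The first lemma adapts the connected sum argument of \cite[Section 11]{LLS20}.

\begin{lemma}\label{sum}
If a knot $K_2$ has an inert class of level $s$, then $t(K_1\#K_2)\geq t(K_1)+s$ for every knot $K_1$.
\end{lemma}
\begin{proof}
Tensor with a cycle representing the inert class $\omega$, and apply the saddle $K_1\sqcup K_2\to K_1\#K_2$. This gives a filtered map $C(K_1)\to C(K_1\#K_2)$ of degree $s$. The saddle kills $\lee_o\otimes\lee_{\bar o}$ and $\lee_{\bar o}\otimes\lee_o$. So our map sends the two Lee classes to the two Lee classes, up to sign. The associated graded map commutes with $\alpha$, by \ref{maps}, \ref{kunneth} and the inertness of $\omega$. Thus, if $q$ is $\alpha$-full or $\alpha$-half-full for $K_1$, then so is $q+s$ for $K_1\#K_2$.
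\end{proof}

Let $K$ and $W$ be as in Lemma \ref{companion}, and put $s=j+1$. Apply Lemma \ref{sum} to both $W$ and $-W$, and use concordance invariance. For every knot $K_1$, this gives
\begin{equation}\label{shift}
t(K_1\#W)=t(K_1)+s,\qquad t(K_1\#-W)=t(K_1)-s.
\end{equation}

\begin{proposition}\label{values}
Suppose that $z^*(1)\in H^0(X;\F)$ is nonzero for every field $\F$. Then $s^\F(K)=s$ for all $\F$. The knot $J=K\#-W$ has Alexander polynomial $1$ and satisfies $s^\F(J)=r_-^\alpha(J)=s_-^\alpha(J)=0$ for all $\F$ and $\alpha$. If $z^*(1)\in\alpha H^*(X;\F_p)$, then $s_+^\alpha(J)=2$. Otherwise, $r_+^\alpha(J)=s_+^\alpha(J)=0$.
\end{proposition}
\begin{proof}
Over $\F$, the map $H^0(\Fil_j)\to H^0(C(K))$ is an isomorphism, and $\pi$ maps $H^0(\Fil_j)$ onto the line spanned by $\psi\neq0$. The image of $H^0(\Fil_{j+2})$ is the kernel of $\pi$, so $s^\F(K)=j+1$. We also see that $j$ is $\alpha$-full if and only if $\psi\in\im\alpha$. This computes $s_+^\alpha(K)$.

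Suppose that $j+2$ is $\alpha$-half-full. Choose $u\in H^0(\Fil_{j+2})$ with $\pi(u)\in\im\alpha$ and $\iota(u)=\lambda\lee_o+\mu\lee_{\bar o}\neq0$. Since $\lambda\psi\pm\mu\psi=0$, both $\lambda$ and $\mu$ are nonzero. Multiplication by $x$ at a basepoint fixes one Lee class and kills the other. So $\pi(xu)=x\pi(u)$ is a nonzero multiple of $\psi$. Multiplication by $x$ is given by merging with an unknot labeled $x$, so it commutes with $\alpha$. Thus $\psi\in\im\alpha$. In other words, $r_+^\alpha(K)=s$ whenever $\psi\notin\im\alpha$.

For the mirror, Lemma \ref{sum} gives $0=t(-K\#K)\geq t(\overline K)+s$. Since $t(\overline K)\geq s^{\F_p}(\overline K)=-s$, we have $t(\overline K)=-s$. The statements about $J$ now follow from (\ref{shift}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K$ be any knot. If $\alpha=\beta\gamma$, then $\im\alpha\subset\im\beta$, so $S(K)$ is closed under left divisors. If $\alpha$ acts as zero on $Kh(K;\F_p)$, then $\alpha\notin S(K)$. This is the case when the degree of $\alpha$ is large. It is also the case when $p$ is large, because $Kh(K)$ then has no $p$-torsion, and every operation in $\A^+$ other than a multiple of the Bockstein has degree at least $2p-2$. So $S(K)$ is finite.

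Conversely, let $S=\{\alpha_1,\ldots,\alpha_r\}$ be closed under left divisors. If $S$ is empty, take the unknot. Otherwise, let $\alpha_i\in\A_{p_i}$ have degree $n_i$. Let $Z_i$ be the $0$-skeleton of a CW model of finite type for $\Sigma^{-n_i}H\F_{p_i}$. Restriction to $Z_i$ is an isomorphism on cohomology in negative degrees, and is injective in degree $0$. Let $u_i\in H^{-n_i}(Z_i;\F_{p_i})$ be the fundamental class. Since $\alpha_iu_i$ lies in the top degree, it is induced by a map $y_i:Z_i\to S^0$. Put
\[
X_i=Z_i\vee S^0,\qquad z_i=(y_i,p_i):X_i\to S^0,\qquad \psi_i=z_i^*(1).
\]
Over $\F_{p_i}$ we have $\psi_i=\alpha_iu_i\neq0$, and this class lies in the image of $\beta\in\A^+$ exactly when $\beta$ is a left divisor of $\alpha_i$. In any other characteristic, $\psi_i$ is nonzero on the summand $S^0$. It lies in the image of no $\beta$, since $X_i$ then has no cohomology in negative degrees.

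Let $X$ be the fiber of the map $\bigvee_{i=1}^rX_i\to\bigvee_{i=2}^rS^0$ with components $z_i-z_1$, and let $z:X\to S^0$ be induced by $z_1$. Over any field, the classes $\psi_i-\psi_1$ are linearly independent. Therefore
\[
H^*(X;\F)=\Bigl(\bigoplus_iH^*(X_i;\F)\Bigr)\Big/\langle\psi_i-\psi_1\rangle,
\]
and $z^*(1)\neq0$ is the common class of the $\psi_i$. It lies in $\im\beta$ exactly when some $\sum\lambda_i\psi_i$ with $\sum\lambda_i=1$ lies in the image of $\beta$ on the direct sum. This happens exactly when some $\psi_i$ lies in $\beta H^*(X_i)$, that is, when $\beta\in S$. Proposition \ref{values} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{squares}]
Let $J_k=K_k\#-W_k$ be the knot just constructed for $S=\{\Sq^{2^k}\}$. Write $j_k$ and $\psi_k$ for the grading and the class attached to $K_k$. Only the linear independence remains to be proved. A nontrivial relation gives a concordance between connected sums $J'$ and $J''$ of knots $J_l$, with no index in common. Let $k$ be the least index that occurs, say in $J'$, and let $\alpha=\Sq^{2^k}$. By Lemma \ref{sum}, we have $s_+^\alpha(J')\geq s_+^\alpha(J_k)=2$. So $s_+^\alpha(J'')=2$.

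In particular, $J''$ is a nonempty sum, with indices $l_1,\ldots,l_d>k$. By (\ref{shift}), the integer $s(K'')-1$ is $\alpha$-full for $K''=K_{l_1}\#\cdots\#K_{l_d}$. So $\lee_o=\iota(u)$ for some $u\in H^0(\Fil_{s(K'')-1})$ with $\pi(u)\in\im\alpha$. The $d-1$ saddles from $K''$ to $K_{l_1}\sqcup\cdots\sqcup K_{l_d}$ carry $u$ to filtration level $j_{l_1}+\cdots+j_{l_d}$, at which the split union is bounded. Hence $\psi_{l_1}\otimes\cdots\otimes\psi_{l_d}\in\im\alpha$.

On the other hand, $\Sq^{2^l}$ is indecomposable. So for $l>k$ there is a linear form on $Kh^{*,j_l}(K_l;\F_2)$ that is $1$ on $\psi_l$ and vanishes on the images of $\Sq^1,\ldots,\Sq^{2^k}$. By the Cartan formula, the tensor product of these forms vanishes on $\im\alpha$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stems}]
Let $X$ be the cofiber of $\theta:S^{-1}\to S^{-k-1}$, and let $z:X\to S^0$ be the collapse onto the top cell. Then $z^*(1)$ is nonzero over every field, and $z$ has no section because $\theta\neq0$. Theorem \ref{realization} and Proposition \ref{values} give $s^\F(K)=j+1$ and $g_4(K)=(j+3)/2$. Since $g_4(W)=(j+1)/2$, the knot $J=K\#-W$ is not slice. If all operations in $\A^+$ vanish on $X$, then all of the invariants of $J$ in Proposition \ref{values} are zero.
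\end{proof}

\appendix

\section{Estimates for cables}\label{cables}

We keep the notation of Section \ref{bracket}. Let $\Spl$ be the set of all shifted split tangles. The class $\langle\Spl\rangle$ is closed under multiplication by any tangle.

\begin{lemma}\label{crude}
For every $M$, we have $B_n(N)\in\langle\Spl,\Hi_M\rangle$ for all large $N$.
\end{lemma}
\begin{proof}
Let $F_n$ be the $n$-cable of one negative curl. It is a negative full twist with a negative curl on each strand. The only resolution of the twist without a turnback is the all-$1$ resolution. In $F_n$, this term has shift $n(n-1)/2+3n/2$. So $F_2\in\langle\Spl,\Id\{4\}\rangle$, and hence $F_2^N\in\langle\Spl,\Id\{4N\}\rangle$.

Similarly, $F_4$ is built from $\Id\{12\}$ and finitely many tangles $uu'\{k\}$. Here $u$ has four ends on the left, two ends on the right and one turnback, and $u'$ is crossingless without closed components. Choose $k_0\leq12$ below all of these shifts $k$. Retracting the turnback gives $F_4u\simeq uF_2$. So $F_4^N=F_4^{N-1}F_4$ is built from $F_4^{N-1}\{12\}$ and the complexes $uF_2^{N-1}u'\{k\}$. By induction,
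\[
B_4(N)=F_4^N\in\langle\Spl,\Hi_{4(N-1)+k_0}\rangle.
\]

Let $T$ be the $2$-cable of the right-handed trefoil, drawn as a three-crossing $2$-braid with one strand closed. It has $12$ crossings, and its all-$0$ resolution is $\Id$ together with two circles. A resolution with $r$ crossings $1$-smoothed has shift $r-6$ and at most $r+2$ circles. After delooping, $T\in\langle\Hi_{-8}\rangle$. Thus $TF_2^3\in\langle\Spl,\Hi_4\rangle$, and $B_2(N)=(TF_2^3)^N\in\langle\Spl,\Hi_{4N}\rangle$.
\end{proof}

\begin{lemma}\label{raise}
We have $R\,\Spl_w\subset\langle\Spl_{w+2}\rangle$ and $R\,\Hi_M\subset\langle\Hi_M\rangle$. For $n=2$, the complex $Ra$ is equivalent to $a\{2\}$ in homological degree $1$.
\end{lemma}
\begin{proof}
Multiplying a crossingless tangle by a term of $E$ creates at most $n/2$ circles and adds a shift of at least $n/2$. This proves the claim about $\Hi_M$.

Write $A=\Z\{-1\}\oplus\Z\{1\}$ for the module of a circle. When a saddle splits a circle from an arc, the component that labels the new circle by $x$ is the identity. For $n=2$, Gaussian elimination therefore reduces $Ra=[a\to a\otimes A\{1\}]$ to $a\{2\}$. For $n=4$, we have
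\begin{align*}
Ra&=\bigl[a\longrightarrow (a\otimes A^{\otimes2}\{2\})\oplus (b\otimes A\{2\})\longrightarrow a\otimes A\{3\}\bigr],\\
Rb&=\bigl[b\longrightarrow (a\otimes A\{2\})\oplus (b\otimes A^{\otimes2}\{2\})\longrightarrow a\otimes A^{\otimes2}\{3\}\bigr].
\end{align*}
In $Ra$, the first term cancels $a\otimes x\otimes x\{2\}$. The remaining terms are $a\{k\}$ with $k\geq2$ and $b\{k\}$ with $k\geq1$. In $Rb$, the first term cancels $b\otimes x\otimes x\{2\}$. The saddle $\bar ab\to\bar bb$ splits a circle, so $a\otimes x\{2\}$ cancels $a\otimes x\otimes x\{3\}$. The remaining terms are $a\{k\}$ with $k\geq3$ and $b\{k\}$ with $k\geq2$. Since $a$ is on and $b$ is off, the weight rises by at least $2$ in each case.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cable}]
Take $N$ as in Lemma \ref{crude}. Only finitely many split tangles are needed to build $B$, so $B\in\langle\Spl_w,\Hi_M\rangle$ for some $w$. Retracting caps along $B$ shows that $EB\in\langle\Spl_0\rangle$. By Lemma \ref{raise} and the triangle $RB\to B\to EB$, we may replace $w$ by $\min(0,w+2)$. After finitely many steps, we obtain $B\in\langle\Spl_0,\Hi_M\rangle$. Lemma \ref{raise} then gives the claim for each $k$. For $n=2$, it also gives $REB\simeq Ra\bar a\{1\}\simeq a\bar a\{3\}$ in homological degree $1$.
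\end{proof}

\section{Cubes and simplicial complexes}\label{simplicial}

\begin{lemma}\label{total}
Let $\Delta$ be a simplicial complex on $V$, including the empty face. Let $\Y$ be a $V$-cube of spectra, with arrows $\Y(v)\to\Y(v')$ for $v'\subset v$. Suppose that $\Y(v)$ is contractible for $v\notin\Delta$, and that $\Y(v)\to\Y(\emptyset)$ is an equivalence for $v\in\Delta$. Then the total cofiber of $\Y$ is $\Y(\emptyset)\wedge\Sigma\Delta$. For a facet $\sigma$, the projection onto the face $\{v\supset\sigma\}$ of the cube corresponds to collapsing the complement of the open simplex $\sigma$.
\end{lemma}
\begin{proof}
No arrow leads from a face of $\Delta$ to a non-face. So $\Y$ is the homotopy left Kan extension of its restriction to the faces. This restriction is equivalent to the constant diagram on $\Y(\emptyset)$, through the maps to the terminal vertex $\emptyset$. Hence $\Y\simeq\Y(\emptyset)\wedge1_\Delta$, where $1_\Delta$ is $S^0$ on faces and a point on non-faces. The total cofiber of $1_\Delta$ is the cofiber of
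\[
\Delta_+\simeq\operatorname*{hocolim}_{v\neq\emptyset}1_\Delta(v)\longrightarrow S^0,
\]
which is $\Sigma\Delta$. The part of $1_\Delta$ supported on $\{v\not\supset\sigma\}$ is $1_{\Delta\setminus\{\sigma\}}$, and this gives the last claim.
\end{proof}

\begin{lemma}\label{graph}
For every map $z:X\to S^0$ of finite spectra, there are a graph $G$ and a maximal independent set $\sigma$ satisfying \ref{Gtype}--\ref{Gmatch}.
\end{lemma}
\begin{proof}
Extend $z$ to a cofiber sequence $S^{-1}\to Y\to X\to S^0$. For large $m$, the $m$-fold suspension of the first map is represented by a map $\varphi$ from $S^{m-1}$ to a finite simplicial complex. Triangulate $S^{m-1}$ as the join $O=\{1,1'\}*\cdots*\{m,m'\}$, and make $\varphi$ simplicial on a subdivision of $O$. Triangulate $O\times[0,1]$ with $O$ at one end and this subdivision at the other. Attach the simplicial mapping cylinder of $\varphi$ to the second end. We obtain a complex $P$ in which $O$ has a collar, and the inclusion $O\subset P$ represents $\varphi$.

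Let $P'$ be the barycentric subdivision of $P$ relative to $O$. Its simplices are the joins $\rho*\hat\tau_1*\cdots*\hat\tau_k$, where $\rho\subset\tau_1\subset\cdots\subset\tau_k$, the simplex $\rho\in O$ may be empty, and $\tau_i\notin O$. Since $O$ is a flag complex, this description shows that $P'$ is flag and that $O$ is a full subcomplex of it. Therefore $\Delta=P'\cup(0*O)$ is flag, where $0$ is a new vertex. The simplex $\sigma=\{0,1,\ldots,m\}$ is a facet of $\Delta$. The complex $\Delta$ is the mapping cone of $\varphi$, and collapsing onto $\sigma$ agrees up to sign with collapsing $P'$. This gives \ref{Gtype} for any graph with $I(G)=\Delta$.

Let $G$ have an edge for each pair of vertices that is not an edge of $\Delta$. Since $\Delta$ is flag, we have $I(G)=\Delta$. Since $\sigma$ is a facet, each vertex outside $\sigma$ has a neighbor in $\sigma$. If a vertex has an even number of such neighbors, double one of its edges to $\sigma$. This gives \ref{Godd} without changing $I(G)$.

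A vertex outside $\sigma$ has $i$ as its only neighbor in $\sigma$ exactly when it lies in the link of $\sigma\setminus\{i\}$. For $i\geq1$, the only such vertex is $i'$. For $i=0$, the only such vertex is the barycenter of the unique $m$-simplex of the collar containing $\{1,\ldots,m\}$. The edges from these vertices to $\sigma$ were not doubled, so \ref{Gridge} holds. Finally, \ref{Gmatch} holds because $0*O$ is a full subcomplex of $\Delta$.
\end{proof}

\end{document}
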